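\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Expanders with almost linear second eigenvalue multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large $n$, we construct an $n$-vertex expander of bounded degree whose second adjacency eigenvalue has multiplicity $n^{1-o(1)}$. The upper bound $O(n/\log n)$ for expanders, due to Jiang, Tidor, Yao, Zhang and Zhao, therefore cannot be improved by a power of $n$. The second eigenvalue is a fixed integer, and multiplicity $n^{1-\varepsilon}$ can be combined with an adjacency spectral gap $\gg_\varepsilon(\log\log n)^{-2}$. The graphs are not regular. The proof uses electrical networks to reduce the degree of a Wenger graph without splitting its second eigenvalue.
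\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected graph on $n$ vertices, and let $\lambda_1(G)>\lambda_2(G)\geq\cdots\geq\lambda_n(G)$ be the eigenvalues of its adjacency matrix. The first eigenvalue is simple, but the second need not be. We write $\mu(G)$ for the multiplicity of $\lambda_2(G)$.

In their work on equiangular lines, Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} proved that $\mu(G)=O(n/\log\log n)$ for graphs of bounded degree, and they asked how large $\mu(G)$ can be. McKenzie, Rasmussen and Srivastava \cite{MRS} improved the upper bound for regular graphs. In the other direction, Cayley graphs of $\mathrm{PSL}_2(\F_p)$ have $\mu(G)\gg n^{1/3}$. Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} found Cayley graphs with $\mu(G)\geq n^{2/5}-1$, and irregular graphs with $\mu(G)\geq\sqrt{n/\log_2 n}$. They asked whether one can pass $\sqrt n$, and whether there is an upper bound of the form $n^{1-c}$. Schildkraut \cite{Schildkraut} showed that the multiplicity can be unbounded even when $\lambda_2$ is fixed.

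We study this question for expanders. Say that $G$ is a \emph{$c$-expander} if every set $A$ of at most $n/2$ vertices has at least $c|A|$ neighbours outside $A$. Expanders are a natural class in which to hope for a power saving. For them the argument of \cite{JTYZZ} gives the stronger bound $\mu(G)=O(n/\log n)$; see \cite[Remark 1.3(a)]{HSZZ}. Moreover, the graphs with multiplicity $\sqrt{n/\log_2 n}$ depend on long subdivided edges, so they are not expanders. We show that there is nevertheless no power saving.

\subsection{Results}
All implied constants below are absolute, and $\log$ is the natural logarithm.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. Let $n$ be sufficiently large, and let $4(\log n)^{-1/3}\log\log n\leq\varepsilon<1$. Then there is a simple bipartite $c$-expander $G$ on $n$ vertices, of maximum degree at most $400$, such that
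\[
\lambda_2(G)=20,\qquad \mu(G)\geq n^{1-\varepsilon},\qquad
\lambda_1(G)-\lambda_2(G)\geq c\left(\frac{\varepsilon}{\log\log n}\right)^2.
\]
\end{theorem}

The smallest allowed value of $\varepsilon$ gives
\[
\mu(G)\geq n\exp\left(-4(\log n)^{2/3}\log\log n\right).
\]
Thus the largest second eigenvalue multiplicity of an $n$-vertex $c$-expander of maximum degree at most $400$ is $n^{1-o(1)}$. For irregular graphs, expansion does not control $\lambda_1-\lambda_2$, so the last inequality in Theorem \ref{thm:main} is a separate assertion. It may be compared with \cite[Theorem 1.7]{HSZZ}, which gives graphs with spectral gap $\gg 1/\log n$ and many eigenvalues close to $\lambda_2$.

We deduce Theorem \ref{thm:main} from a version in which the multiplicity is known exactly.

\begin{theorem}\label{thm:exact}
There are constants $C,c>0$ with the following property. Let $h\geq C$ be an integer, let $Q=4^h$, and let $m$ be a perfect square with $1\leq m\leq Q/4$. For every $n\geq Q^m e^{Ch^2}$, there is a simple bipartite $c$-expander $G$ on $n$ vertices, of maximum degree at most $400$, such that
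\[
\lambda_2(G)=20,\qquad \mu(G)=\binom Qm,\qquad \lambda_1(G)-\lambda_2(G)\geq c/h^2.
\]
\end{theorem}

The expansion comes from a general criterion, which has no expansion hypothesis. Call a symmetric integer matrix $M$ \emph{admissible} if its diagonal entries are positive, its other entries are nonpositive, and the absolute values of the entries in each row sum to at most $388$. Given an involution $\sigma$ of the index set, call a vector $y$ \emph{even} if $y\circ\sigma=y$, and \emph{odd} if $y\circ\sigma=-y$.

\begin{theorem}\label{thm:criterion}
There are constants $C,c>0$ with the following property. Let $M$ be an admissible matrix indexed by $V$, and let $\sigma$ be a fixed-point-free involution of $V$ which preserves $M$. Let $0<\eta\leq1$ and $\gamma>0$, and suppose that
\begin{enumerate}
\item[(i)] on odd vectors, $M$ is positive semidefinite, with kernel of dimension $\mu\geq1$;
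\item[(ii)] $\langle y,My\rangle\geq\eta\|y\|^2$ on some hyperplane in the space of even vectors;
\item[(iii)] the least eigenvalue of $M$ is at most $-\gamma$.
\end{enumerate}
Then for every $n\geq C|V|/\eta$, there is a simple bipartite $c$-expander $G$ on $n$ vertices, of maximum degree at most $400$, with $\lambda_2(G)=20$, $\mu(G)=\mu$ and $\lambda_1(G)-\lambda_2(G)\geq c\gamma$.
\end{theorem}

\subsection{Proofs}
We look for a sparse matrix with nonpositive off-diagonal entries, exactly one negative eigenvalue, and a large kernel. These are the matrices in the definition of Colin de Verdi\`ere's invariant \cite{CdV}, without his transversality condition.

The multiplicity comes from an elementary fact. A monic polynomial of degree $m$ over $\F_Q$ has at most $m$ roots, and when $m$ is small, about $Q^m/m!$ of them have exactly $m$. Cioab\u a, Lazebnik and Li \cite{CLL} showed that the eigenvalues of the Wenger graphs \cite{Wenger} are determined by such root counts. These graphs therefore have a very degenerate second eigenvalue, but their degree is $Q$.

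The usual way to reduce the degree is a replacement product \cite{RVW}, which substitutes a sparse graph for a clique. In general this splits the eigenvalue. We use instead a sparse electrical network whose response is \emph{exactly} that of a clique. It has two parts. Randomly matched trees carry almost all of the current and account for the spectral gap. A second, weak network cancels their error.

To prove Theorem \ref{thm:criterion}, we hang a binary tree from each index and join the leaves, in pairs exchanged by $\sigma$, to a cubic expander. Odd vectors cancel at the junctions, so the kernel is unchanged. Even vectors are perturbed by an amount exponentially small in the depth of the trees, which (ii) absorbs. Ganguly and Srivastava \cite{GS} used a similar cancellation at the leaves of paired trees to construct localized eigenvectors.

\subsection{Remarks and further directions}
We do not settle the question for regular expanders or for Cayley graphs. A regular expander has $\lambda_1-\lambda_2$ bounded away from zero, whereas our lower bound for this gap tends slowly to zero. The loss comes from the random trees, whose depth is of order $\log Q$. We do not know whether multiplicity $n^{1-o(1)}$ is compatible with bounded degree and a constant adjacency gap.

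The numbers $400$ and $20$ have not been optimized. It would also be interesting to know whether the multiplicity can reach $n/(\log n)^{O(1)}$.

\section{Responses of networks}\label{sec:networks}

A \emph{network} is a finite loopless multigraph with a conductance $c_e>0$ on each edge, together with a set of \emph{terminals} which meets every component. It is a \emph{unit network} if all conductances are $1$. The \emph{energy} of a real function $u$ on the vertices is
\[
E(u)=\sum_{e=ab}c_e(u(a)-u(b))^2.
\]

\begin{definition}
The \emph{response} of a network is the symmetric matrix $\Lambda$, indexed by the terminals, for which $\langle\varphi,\Lambda\varphi\rangle$ is the least energy of an extension of $\varphi$ to all vertices.
\end{definition}

We use the following standard facts. The minimizing extension is unique and takes values between $\min\varphi$ and $\max\varphi$. The response is a Schur complement of the matrix of $E$, and responses add when networks are glued along terminals. A connected network with two terminals $x,y$ has \emph{resistance} $-1/\Lambda_{xy}$, which obeys the series and parallel laws.

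By a \emph{Laplacian} we mean a symmetric matrix $\Lambda$ with zero row sums. Its \emph{weights} are the numbers $-\Lambda_{xy}$ for $x\neq y$. Every response is a Laplacian. If a $D\times D$ Laplacian has weights in $[0,b]$, then it is positive semidefinite and has operator norm at most $Db$.

\section{Networks with prescribed response}\label{sec:response}

We first realize a rational resistance, using a number of vertices polynomial in its size and in the logarithm of its denominator. The link between continued fractions and ladder networks is classical. We write the resistance as a sum in order to control the partial quotients, in the spirit of \cite{Bourgain}.

For a rational number $x\in[0,1)$, let $S(x)$ be the sum of its partial quotients, with $S(0)=0$. A theorem of Yao and Knuth \cite{YK} gives
\begin{equation}\label{eq:YK}
\sum_{p=0}^{b-1}S(p/b)=O\left(b(\log b)^2\right)\qquad(b\geq2).
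\end{equation}

\begin{lemma}\label{lem:resistor}
Let $q\geq3$ be an integer, and let $R\in q^{-1}\Z$ with $R\geq8$. There is a connected unit network of resistance $R$, with two terminals of degree one, maximum degree at most $3$, and $O(R+(\log q)^9)$ vertices.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $a\geq1$ be an integer, and let $\rho\in a^{-1}\Z$ with $\rho\geq2a$. Choose $0\leq j<a$ so that $\rho-j(1-1/a)$ is an integer. This integer is at least $j+1$. For $a\geq2$, a cycle of length $a$ has resistance $1-1/a$ between adjacent vertices. So we obtain resistance $\rho$ by placing $j+1$ nonempty paths and $j$ such cycles alternately in series. The terminals have degree one, the maximum degree is at most $3$, and there are $O(\rho+a^2)$ vertices.

\emph{Step 2.} Let $x=[0;a_1,\ldots,a_r]\in(0,1)$, and let $N\geq2S(x)^2$ be an integer. We realize resistance $Nx$ with terminals of degree at most $2$, maximum degree at most $3$, and $O(NS(x))$ vertices. Step 1 realizes $N/a_1$, which settles the case $r=1$. For $r\geq2$, put $x'=[0;a_3,\ldots,a_r]$, with $x'=0$ if $r=2$. Then
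\[
\frac1{Nx}=\frac{a_1}{N}+\frac1{Na_2+Nx'}.
\]
Take the network for $Nx'$ given by induction, or a single vertex if $x'=0$. Attach nonempty paths of total length $Na_2$ at its two ends, and put the result in parallel with the network for $N/a_1$.

\emph{Step 3.} Put $N=N(q)=\lceil C_0(\log q)^4\rceil$, where $C_0$ is a large absolute constant, and suppose that $R\geq2N+3$. Write $R/N=p/b$ with $b=qN$. Averaging \eqref{eq:YK} over the decompositions of $p$ as a sum of two residues modulo $b$, we find $x_1,x_2\in[0,1)$ with
\[
x_1+x_2\equiv R/N\pmod 1,\qquad S(x_1)+S(x_2)=O\left((\log b)^2\right).
\]
If $C_0$ is large enough, then $N\geq2S(x_i)^2$. The number $R-Nx_1-Nx_2$ is an integer, and it is at least $3$. Take three nonempty paths of this total length, and place the networks for $Nx_1$ and $Nx_2$ between them in series. This realizes $R$ with $O(R+(\log q)^6)$ vertices.

\emph{Step 4.} Suppose that $8\leq R<2N(q)+3$. Put $R_0=\lceil R\rceil$ and
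\[
R'=\frac{R_0(R-2)}{R_0-R+2},\qquad\text{so that}\qquad\frac1{R-2}=\frac1{R_0}+\frac1{R'}.
\]
Then $2R\leq R'\leq R^2$, and $q'R'\in\Z$ for the integer $q'=q(R_0-R+2)\in[2q,3q)$. A network for $R'$ gives one for $R$: put it in parallel with a path of length $R_0$, and add an edge at each end. Each repetition at least doubles the resistance and at most triples the denominator. Hence Step 3 applies after $O(1+\log\log q)$ repetitions. All the resistances which occur are $O((\log q)^8)$, and the lemma follows.
\end{proof}

Next we treat many terminals. The main operation is the removal of a pendant resistor from each terminal, as in the layer stripping of planar networks \cite{CIM}.

\begin{proposition}\label{prop:weak}
Let $Q=2^k\geq4$ and $\delta=Q^{-8}$. Let $\Lambda$ be a $Q\times Q$ Laplacian with weights in $[\delta,2\delta]$ and entries in $q^{-1}\Z$, where $q\geq3$ is an integer. Then $\Lambda$ is the response of a connected unit network of maximum degree at most $4$, with at most $e^{O(k^2)}(\log q)^9$ vertices. Each terminal is the free end of a pendant path of length $Q$.
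\end{proposition}

\begin{proof}
Say that a Laplacian has \emph{type $j$} if it has size $2^{k-j}$, its weights lie in $[6^{-j}\delta,2^{j+1}\delta]$, and its entries have a common denominator $q_j\geq3$ with $\log q_j\leq(2Q)^j\log q$. By downward induction on $j$, we realize every such Laplacian by a network whose terminals have degree one.

For $j=k-1$, we need a resistance between $Q^7$ and $Q^{11}$ with denominator at most $q_j$. Lemma \ref{lem:resistor} provides it.

Now let $\Lambda$ have type $j\leq k-2$. Then $\|\Lambda\|\leq2Q\delta$, so $Q\|\Lambda\|\leq1/2$. The matrix
\[
\Lambda'=\Lambda(I-Q\Lambda)^{-1}
\]
is a Laplacian, and
\[
\|\Lambda'-\Lambda\|\leq2Q\|\Lambda\|^2\leq8Q^3\delta^2\leq\tfrac12Q^{-3}\delta\leq\tfrac12\,6^{-j}\delta.
\]
Its weights therefore lie in $[\frac12 6^{-j}\delta,\,2^{j+2}\delta]$. Its entries have the common denominator $\det(q_jI-Qq_j\Lambda)$, a positive integer which is at most $q_j^Q$.

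Divide the terminals into four equal parts, and consider the six unions of two parts. A pair of terminals lies in one or three of these unions. Share its weight equally among them. This writes $\Lambda'$ as a sum of six Laplacians of type $j+1$. Realize each of them by induction, and glue the six networks along their terminals. The result is connected, has response $\Lambda'$, and has terminals of degree $3$.

Finally, attach a path of length $Q$ to each terminal, and take the free ends as the new terminals. Minimizing $Q^{-1}\|\varphi-\psi\|^2+\langle\psi,\Lambda'\psi\rangle$ over $\psi$ shows that the new response is $\Lambda'(I+Q\Lambda')^{-1}=\Lambda$.

Fewer than $6^k$ Laplacians occur in the recursion. Each contributes $O(Q^{11}+(2Q)^{9k}(\log q)^9)$ vertices, which gives the stated bound.
\end{proof}

These networks conduct too weakly to give the spectral gap, so we use them only as a correction. From now on, $h$ is a sufficiently large integer, and
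\[
Q=4^h,\qquad t=20h,\qquad\delta=Q^{-8}.
\]
Let $\Pi$ be the orthogonal projection of $\R^Q$ onto the vectors with sum zero. It is the Laplacian with all weights equal to $1/Q$.

Take $Q$ complete rooted $4$-ary trees of depth $t$, with their roots as terminals. Give the edges between levels $j-1$ and $j$ conductance $4^{-j}$. Join all $Q4^t$ leaves by a perfect matching whose edges have conductance $4^{-t}$. We call the result a \emph{tree network}.

\begin{lemma}\label{lem:trees}
There are a number $\kappa_0$ with $1/(9t)\leq\kappa_0\leq4/(3t)$, and a tree network whose response $\Lambda$ satisfies $|\Lambda_{xy}+\kappa_0/Q|\leq\delta/4$ for all $x\neq y$.
\end{lemma}

\begin{proof}
Choose the matching uniformly at random. The Laplacian $\E\Lambda$ is invariant under all permutations of the terminals, so it equals $\kappa_0\Pi$ for some $\kappa_0$. In particular, $\E\Lambda_{xx}=\kappa_0(1-1/Q)$.

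The function equal to $1-j/t$ on level $j$ of the tree at $x$, and zero elsewhere, has energy $1/t$. This gives the upper bound for $\kappa_0$.

A leaf is matched within its own tree with probability at most $1/Q$. So with probability at least $1/2$, at least half of the leaves below $x$ are matched into other trees. Each of these leaves determines a path of $2t+1$ edges from $x$ to another terminal, and an edge $e$ lies on at most $4^tc_e$ of these paths. Let $u$ be $1$ at $x$ and $0$ at the other terminals. By Cauchy--Schwarz, its squared increments along each path sum to at least $1/(2t+1)$. Adding over the paths gives $E(u)\geq1/(4t+2)$. Hence $\kappa_0\geq1/(8t+4)\geq1/(9t)$.

We now use the concentration inequality for random pairings \cite[Theorem 2.19]{Wormald}. Let $Z$ be a function of a uniformly random perfect matching on $N$ points, which changes by at most $b$ when two pairs are replaced by two other pairs on the same four points. Then
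\[
\mathbb P(|Z-\E Z|\geq a)\leq2\exp\left(-a^2/(Nb^2)\right).
\]
Take $Z=\langle\varphi,\Lambda\varphi\rangle$, where $\varphi$ is the indicator of one or two terminals. The minimizing extension has values in $[0,1]$. Using it as a test function after a switch shows that we may take $b=2\cdot4^{-t}$. With $N=Q4^t$ and $a=\delta/6$, the bound is $2\exp(-Q^3/144)$. There are at most $Q^2$ choices of $\varphi$, so some matching has $|Z-\E Z|\leq\delta/6$ for all of them. The lemma follows by polarization.
\end{proof}

\begin{proposition}\label{prop:clique}
There is a number $\kappa\in(2Q^7)^{-1}\Z$ with $1/(9t)\leq\kappa\leq2/t$, and a connected network $\mathcal K$ with $e^{O(h^2)}$ vertices, whose response is exactly $\kappa\Pi$. It consists of a tree network and a network from Proposition \ref{prop:weak}, glued along their $Q$ terminals.
\end{proposition}

\begin{proof}
Take $\kappa_0$ and $\Lambda$ from Lemma \ref{lem:trees}. Choose $\kappa\in(Q\delta/2)\Z$ with $5\delta/4\leq(\kappa-\kappa_0)/Q\leq7\delta/4$. Then $\kappa\Pi-\Lambda$ is a Laplacian with weights in $[\delta,2\delta]$. The matrix $4^t\Lambda$ is a Schur complement of an integer matrix whose size and entries are at most $Q^{O(1)}$. By Cramer's rule, $\kappa\Pi-\Lambda$ has a common denominator $q$ with $\log q\leq Q^{O(1)}$. Now apply Proposition \ref{prop:weak} to $\kappa\Pi-\Lambda$.
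\end{proof}

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

We enlarge $M$ to a matrix $\widehat M$, determine the signs of its eigenvalues, and then turn it into a graph.

\subsection{The enlarged matrix}
Let $\ell$ be the least integer with $2^\ell\geq6/\eta$. Make each $v\in V$ the root of a complete binary tree of depth $\ell$. Let $U$ be the set of vertices of these trees, so that $|U|=O(|V|/\eta)$. The involution $\sigma$ extends to $U$ by permuting the trees.

There is a constant $c_0>0$ such that, on every sufficiently large even number of vertices, there is a simple cubic graph in which each set $A$ of at most half the vertices sends at least $c_0|A|$ edges to its complement \cite{Bollobas}. Take such a graph, with vertex set $W$, where $|W|\geq2^{\ell-1}|V|$. Choose a map $\pi$ from the leaves of the trees to $W$ whose nonempty fibres are exactly the pairs $\{x,\sigma x\}$. Let $\sigma$ act trivially on $W$. Put $K=\operatorname{diag}(d_w)-A_W$, where $A_W$ is the adjacency matrix of the cubic graph and the numbers $d_w\in\{5,6\}$ will be chosen later. The eigenvalues of $K$ are at least $2$.

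For $y\in\R^U$, let $y_j$ be its restriction to level $j$, so that $y_0\in\R^V$. Put
\[
F(y)=\sum_{x'\text{ a child of }x}(y(x)-2y(x'))^2,\qquad b_y(w)=\sum_{\pi(x)=w}y(x).
\]
Let $\widehat M$ be the symmetric matrix, indexed by $U\cup W$, of the quadratic form
\[
B(y,z)=\langle y_0,My_0\rangle+F(y)+\langle z,Kz\rangle-2\langle b_y,z\rangle.
\]
It has integer entries, which are positive on the diagonal and nonpositive elsewhere. The absolute values in each row sum to at most $400$. Since $\sigma$ preserves $\widehat M$, we can treat odd and even vectors separately.

If $(y,z)$ is odd, then $z=0$ and $B(y,z)=\langle y_0,My_0\rangle+F(y)$. Each $y_0$ has a unique extension with $F(y)=0$, obtained by halving at each level. By (i), $\widehat M$ is positive semidefinite on odd vectors, with kernel of dimension $\mu$.

Now let $(y,z)$ be even. Put $a_j=\|y_j\|$ and $e_j=2a_j-\sqrt2\,a_{j-1}$. The triangle inequality, applied to each level, gives $F(y)\geq\sum_{j=1}^\ell e_j^2$. By Cauchy--Schwarz,
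\[
a_\ell=2^{-\ell/2}a_0+\frac12\sum_{j=1}^\ell2^{-(\ell-j)/2}e_j\leq2^{-\ell/2}a_0+\sqrt{F(y)/2}.
\]
It follows that
\[
a_\ell^2\leq3\cdot2^{-\ell}a_0^2+\tfrac34F(y)\leq\tfrac\eta2\|y_0\|^2+\tfrac34F(y).
\]
Since $\|b_y\|^2\leq2a_\ell^2$, we also have
\[
\langle z,Kz\rangle-2\langle b_y,z\rangle\geq2\|z\|^2-2\langle b_y,z\rangle\geq2\|z-b_y/2\|^2-a_\ell^2.
\]
Together these give
\[
B(y,z)\geq\langle y_0,My_0\rangle-\tfrac\eta2\|y_0\|^2+\tfrac14F(y)+2\|z-b_y/2\|^2.
\]
If $y_0$ lies in the hyperplane of (ii), the right side is positive unless $(y,z)=0$. So $\widehat M$ has at most one nonpositive eigenvalue on even vectors.

Finally, take an eigenvector $y_0$ as in (iii), extend it by halving, and put $z=0$. Then $B(y,z)\leq-\gamma\|y_0\|^2$ and $\|y\|^2\leq2\|y_0\|^2$. We conclude that $\widehat M$ has exactly one negative eigenvalue, which is at most $-\gamma/2$, and that its kernel has dimension $\mu$.

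\subsection{The graph}
Start with the vertex set $U\cup W$ and no edges. For each pair $u\neq v$, add $|\widehat M_{uv}|$ new vertices adjacent to both $u$ and $v$. Then attach
\[
400-\widehat M_{vv}-\sum_{u\neq v}|\widehat M_{uv}|
\]
new pendant vertices to each $v\in U\cup W$. This gives a simple bipartite graph $G$ of maximum degree at most $400$. Let $D$ be its biadjacency matrix, with rows indexed by $U\cup W$. Counting common neighbours gives
\[
DD^{T}=400I-\widehat M.
\]
The positive eigenvalues of $G$ are the square roots of those of $DD^T$. Hence $\lambda_2(G)=20$, $\mu(G)=\mu$, and $\lambda_1(G)\geq\sqrt{400+\gamma/2}$. As $\gamma\leq388$, the spectral gap is at least $\gamma/100$.

We can arrange that $G$ has exactly $n$ vertices. With all $d_w=5$ and the smallest allowed $W$, it has $O(|V|/\eta)$ vertices. Increasing $|W|$ by $2$ adds a fixed number of vertices, and changing one $d_w$ from $5$ to $6$ removes one. So every $n\geq C|V|/\eta$ occurs, if $C$ is large enough.

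\subsection{Expansion}
Let $A$ be a set of vertices of $G$, and let $e$ be the number of edges leaving it. The degree is bounded, so it suffices to prove that $\min(|A|,n-|A|)=O(e)$. After passing to the complement if necessary, we may assume that $|A\cap W|\leq|W|/2$. We show that $|A|=O(e)$.

Let $H$ be the graph on $U\cup W$ formed by the trees, the cubic graph, and the edges from $x$ to $\pi(x)$. Each edge of $H$ has its own path of length two in $G$. So at most $e$ edges of $H$ leave $A$, and in particular $|A\cap W|\leq e/c_0$.

Send one unit of mass from each vertex of $A\cap U$ down its tree, dividing it equally at each step, and then along $\pi$ to $W$. The total mass passing through a tree vertex is at most $1+\frac12+\frac14+\cdots=2$. Thus each edge of $H$ carries at most $2$, and each vertex of $W$ receives at most $4$. Mass which does not end in $A\cap W$ must cross an edge leaving $A$. Therefore
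\[
|A\cap U|\leq4|A\cap W|+2e.
\]
Every other vertex of $A$ is adjacent to $A\cap(U\cup W)$ or lies on an edge leaving $A$. Hence $|A|\leq401|A\cap(U\cup W)|+e=O(e)$. This proves Theorem \ref{thm:criterion}. \qed

\section{Constructing the matrix}\label{sec:matrix}

We now build a matrix to which Theorem \ref{thm:criterion} applies, and deduce Theorems \ref{thm:main} and \ref{thm:exact}. Keep the notation of Section \ref{sec:response}. Let $m$ be a perfect square with $1\leq m\leq Q/4$, and put $s=\sqrt{m/Q}$. Then $s$ is rational and $s\leq1/2$.

\subsection{A dense model}
Let $\mathcal P$ be the additive group of polynomials $f\in\F_Q[T]$ of degree at most $m$ whose coefficient $f_m$ of $T^m$ lies in $\F_2$. Let $X=\operatorname{Hom}(\mathcal P,\{\pm1\})$, a group of order $2Q^m$. For $i\in\F_Q$, let $X_i\subset X$ be the annihilator of $\{f:f(i)=0\}$. Evaluation at $i$ maps $\mathcal P$ onto $\F_Q$, so $|X_i|=Q$.

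The set $Y=X\times\F_Q$ is partitioned into \emph{rows} $\{x\}\times\F_Q$, and also into \emph{columns} $xX_i\times\{i\}$. Each row and column has $Q$ points. The incidence graph of rows and columns is a variant of a Wenger graph. Let $P_1$ and $P_2$ be the operators on $\R^Y$ which average over rows and columns, respectively, and put
\[
N=(1+s)I-P_1-P_2.
\]

Define $x_0\in X$ by $x_0(f)=(-1)^{f_m}$, and put $\sigma(x,i)=(x_0x,i)$. The polynomial $(T-i)^m$ shows that $x_0\notin X_i$. Thus $\sigma$ permutes the rows and the columns, and fixes none of them. The next computation follows \cite{CLL}. We have restricted the leading coefficient so that the whole kernel of $N$ is odd.

\begin{proposition}\label{prop:model}
On odd functions, $N$ is positive semidefinite, with kernel of dimension $\binom Qm$. If $\varphi$ is even and has sum zero, then $\langle\varphi,N\varphi\rangle\geq\|\varphi\|^2/Q$.
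\end{proposition}

\begin{proof}
The space $\R^Y$ is the orthogonal sum, over $f\in\mathcal P$, of the spaces of functions
\[
(x,i)\longmapsto x(f)\psi(i),\qquad\psi\in\R^{\F_Q}.
\]
These functions are odd if $f_m=1$ and even if $f_m=0$. On such a space, $P_1$ replaces $\psi$ by its mean, and $P_2$ multiplies $\psi$ by the indicator of the set of roots of $f$ in $\F_Q$.

Let $z$ be the number of these roots. Then $P_1+P_2$ is the sum of the projections onto $z+1$ unit vectors: the constant $Q^{-1/2}$ and the indicators of the individual roots. Its nonzero eigenvalues are those of the Gram matrix of these vectors. This is $I+Q^{-1/2}A$, where $A$ is the adjacency matrix of a star with $z$ edges. So one eigenvalue is $1+\sqrt{z/Q}$, and all the others are at most $1$.

If $f_m=1$, then $z\leq m$, with equality for exactly $\binom Qm$ polynomials. This proves the first assertion. If $f=0$, the top eigenvector is the constant function on $Y$. Every other $f$ with $f_m=0$ has $z\leq m-1$, and
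\[
\sqrt{m/Q}-\sqrt{(m-1)/Q}\geq\frac1{2\sqrt{mQ}}\geq\frac1Q.\qedhere
\]
\end{proof}

\subsection{A sparse model}
Copies of $\mathcal K$ will supply the off-diagonal part of $\kappa N$. One more network is needed to adjust the diagonal. Put
\[
\beta=\kappa(1-s),\qquad\text{so that}\qquad\frac1{18t}\leq\beta\leq\frac2t.
\]
Choose an integer $k\geq1$ with $4\beta\leq4^{-k}<16\beta$, and put $\beta_0=1/(4^k+1)$. Then $2\beta\leq\beta_0\leq16\beta$. The number $R=1/(\beta_0-\beta)$ has order of magnitude $t$, and its denominator is at most $Q^{O(1)}$. Let $\mathcal L$ be the network with two terminals joined by the following two branches in parallel.
\begin{itemize}
\item The first branch is a path. It has three edges of conductance $4^j$ for each $j=1,\ldots,k$, in this order, followed by two more of conductance $4^k$. Its resistance is $1+4^{-k}=1/(1-\beta_0)$.
\item The second branch is a path of $r=\lfloor R\rfloor-8$ unit edges, followed by a network of resistance $R-r$ from Lemma \ref{lem:resistor}.
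\end{itemize}
Thus $\mathcal L$ has resistance $1/(1-\beta)$, and it has $h^{O(1)}$ vertices.

Place a copy of $\mathcal K$ on every row and every column of $Y$, identifying its terminals with the $Q$ points. As $\sigma$ fixes no row or column, we can choose these identifications compatibly with $\sigma$. To each point of $Y$, attach a copy of $\mathcal L$ by its first terminal. We \emph{ground} its second terminal, meaning that all functions are required to vanish there. We call the copies of $\mathcal K$ and $\mathcal L$ \emph{pieces}.

Let $V$ be the set of ungrounded vertices. Then $|V|\leq Q^me^{O(h^2)}$, and $\sigma$ extends to a fixed-point-free involution of $V$ which preserves the network. For $u\in\R^V$, put
\[
q(u)=E(u)-\|u|_Y\|^2.
\]
Minimizing in each piece gives
\begin{equation}\label{eq:reduce}
\min_{u|_Y=\varphi}q(u)=\kappa\langle\varphi,(2I-P_1-P_2)\varphi\rangle-\beta\|\varphi\|^2=\kappa\langle\varphi,N\varphi\rangle,
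\end{equation}
and the minimizer is unique.

The conductances vary widely, but a change of variables makes all coefficients bounded. Let $w(v)$ be the largest conductance of an edge at $v$, and put $y(v)=\sqrt{w(v)}\,u(v)$. Define a symmetric matrix $M$ by
\[
\langle y,My\rangle=16\,q(u).
\]

\begin{proposition}\label{prop:matrix}
The matrix $M$ is admissible. It satisfies the hypotheses of Theorem \ref{thm:criterion} with
\[
\mu=\binom Qm,\qquad\eta\geq e^{-O(h^2)},\qquad\gamma\gg h^{-2}.
\]
\end{proposition}

\begin{proof}
All conductances are powers of $4$, and two edges with a common vertex have conductances within a factor $16$ of each other. So an edge $ab$ contributes $(\alpha y(a)-\alpha'y(b))^2$ to $16q(u)$, where $\alpha,\alpha'\in\{1,2,4\}$ and the term of a grounded endpoint is omitted. Every vertex has degree at most $12$. A point $v\in Y$ has $w(v)=4$, so it contributes the further term $-4y(v)^2$. Hence $M$ is an integer matrix with nonpositive off-diagonal entries and absolute row sums at most $12\cdot32+4=388$. Its diagonal entries are at least $16-4$. It is preserved by $\sigma$.

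Condition (i) follows from \eqref{eq:reduce} and Proposition \ref{prop:model}.

For (ii), let $u$ be even, and suppose that $\varphi=u|_Y$ has sum zero. The same two results give $q(u)\geq\kappa\|\varphi\|^2/Q$. Therefore
\[
\|\varphi\|^2\leq9tQ\,q(u),\qquad E(u)=q(u)+\|\varphi\|^2\leq10tQ\,q(u).
\]
Let $S=e^{O(h^2)}$ bound the number of vertices in a piece. A vertex $v$ of a piece is joined within that piece to some $v'\in Y$ by a path of at most $S$ edges, each of conductance at least $4^{-t}$. If $E'$ is the energy of $u$ in the piece, Cauchy--Schwarz gives
\[
u(v)^2\leq2u(v')^2+2S4^tE'.
\]
Each point of $Y$ lies in three pieces, and $w(v)\leq4^k\leq5t$. Summing over $v$, we obtain
\[
\|y\|^2\leq5tS\left(6\|\varphi\|^2+2S4^tE(u)\right)\leq e^{O(h^2)}q(u),
\]
which is (ii).

For (iii), we give a test function. Let $u=1$ on $Y$ and on all the tree networks. Each point of $Y$ lies on two of the pendant paths from Proposition \ref{prop:weak}. Along each of them, let $u$ decrease linearly to $0$ over the first $200t$ edges; this is possible because $200t\leq Q$. On the first branch of each copy of $\mathcal L$, take the function of least energy from $1$ to $0$. On the second branch, let $u$ decrease linearly to $0$ over the first $r$ edges. Put $u=0$ everywhere else. Since $1/r=\beta_0-\beta+O(t^{-2})$, we have
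\[
\frac{q(u)}{|Y|}=\frac2{200t}+(1-\beta_0)+\frac1r-1=\frac1{100t}-\beta+O(t^{-2})\leq-\frac1{30t}
\]
for large $h$.

It remains to bound $\|y\|^2=\sum_v w(v)u(v)^2$. Level $j\geq1$ of a $4$-ary tree has $4^j$ vertices, each with $w(v)=4^{-j}$, so each tree contributes $O(t)$. The first branch of $\mathcal L$ contributes $O(4^k)=O(t)$, and each linear part contributes $O(t)$. Thus $\|y\|^2=O(t|Y|)$. The Rayleigh quotient now gives (iii) with $\gamma\gg t^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Apply Theorem \ref{thm:criterion} to the matrix of Proposition \ref{prop:matrix}, for which $|V|/\eta\leq Q^me^{O(h^2)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $L=\log n$, $h=\lceil2\varepsilon^{-1}\log L\rceil$ and $Q=4^h$. For large $n$, we have $2\log L\leq h\leq L^{1/3}$. With $C$ as in Theorem \ref{thm:exact}, let $m$ be the largest perfect square such that $Q^me^{Ch^2}\leq n$. Then $1\leq m\leq L/h\leq Q/4$, so Theorem \ref{thm:exact} applies.

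The next perfect square is at most $m+3\sqrt m$, and $\binom Qm\geq(Q/m)^m$. Hence
\[
\log\frac n{\mu(G)}\leq Ch^2+3\sqrt m\log Q+m\log m.
\]
Since $h^3\leq L$, the first two terms are $O(L/h)$. The third is at most $(L/h)\log L$. For large $n$, the sum is at most $2(L/h)\log L\leq\varepsilon L$, so $\mu(G)\geq n^{1-\varepsilon}$. Finally, $h\leq3\varepsilon^{-1}\log\log n$, which gives the spectral gap.
\end{proof}

\section{Examples}

We illustrate the dense model in two cases. They explain where the multiplicity comes from, and they are not used in the proofs.

\subsection{Case $m=1$}
Take $Q=4$, so that $s=1/2$ and $|Y|=32$. The group $\mathcal P$ consists of the four constants and the four polynomials $T+a$. The proof of Proposition \ref{prop:model} gives the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$f$ & Number of such $f$ & Parity & Eigenvalues of $N$\\
\hline
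$0$ & $1$ & even & $-1/2,\ 1/2,\ 1/2,\ 1/2$\\
nonzero constant & $3$ & even & $1/2,\ 3/2,\ 3/2,\ 3/2$\\
$T+a$ & $4$ & odd & $0,\ 1,\ 3/2,\ 3/2$\\
\hline
\end{tabular}
\end{center}
There is one negative eigenvalue, and the kernel is odd and has dimension $4$. For general $Q$ and $m=1$, the kernel has dimension $Q$ and $|Y|=2Q^2$. The polynomials $T+a$ form a single orbit under translation of $T$, and the multiplicity has the square-root size familiar from constructions based on symmetry.

\subsection{Case $m=4$}
Now $|Y|=2Q^5$, and the kernel has dimension $\binom Q4\sim Q^4/24$. The affine group of $\F_Q$ has order less than $Q^2$, so it has $\gg Q^2$ orbits on sets of four roots. They all give the same eigenvalue, because $P_1$ treats all points of a row alike. A network with response only close to $\kappa\Pi$ would in general distinguish these orbits. This is why Proposition \ref{prop:clique} has to be exact.

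\begin{thebibliography}{JTYZZ21}

\bibitem[Bol88]{Bollobas}
B.~Bollob\'as.
\newblock The isoperimetric number of random regular graphs.
\newblock {\em European J. Combin.}, 9:241--244, 1988.

\bibitem[Bou12]{Bourgain}
J.~Bourgain.
\newblock Partial quotients and representation of rational numbers.
\newblock {\em C. R. Math. Acad. Sci. Paris}, 350:727--730, 2012.

\bibitem[CLL14]{CLL}
S.~M. Cioab\u a, F.~Lazebnik, and W.~Li.
\newblock On the spectrum of Wenger graphs.
\newblock {\em J. Combin. Theory Ser. B}, 107:132--139, 2014.

\bibitem[CdV90]{CdV}
Y.~Colin de Verdi\`ere.
\newblock Sur un nouvel invariant des graphes et un crit\`ere de planarit\'e.
\newblock {\em J. Combin. Theory Ser. B}, 50:11--21, 1990.

\bibitem[CIM98]{CIM}
E.~B. Curtis, D.~Ingerman, and J.~A. Morrow.
\newblock Circular planar graphs and resistor networks.
\newblock {\em Linear Algebra Appl.}, 283:115--150, 1998.

\bibitem[GS21]{GS}
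S.~Ganguly and N.~Srivastava.
\newblock On non-localization of eigenvectors of high girth graphs.
\newblock {\em Int. Math. Res. Not. IMRN}, 2021.

\bibitem[HSZZ22]{HSZZ}
M.~Haiman, C.~Schildkraut, S.~Zhang, and Y.~Zhao.
\newblock Graphs with high second eigenvalue multiplicity.
\newblock {\em Bull. Lond. Math. Soc.}, 54:1630--1652, 2022. arXiv:2109.13131.

\bibitem[JTYZZ21]{JTYZZ}
Z.~Jiang, J.~Tidor, Y.~Yao, S.~Zhang, and Y.~Zhao.
\newblock Equiangular lines with a fixed angle.
\newblock {\em Ann. of Math. (2)}, 194:729--743, 2021.

\bibitem[MRS21]{MRS}
T.~McKenzie, P.~M.~R. Rasmussen, and N.~Srivastava.
\newblock Support of closed walks and second eigenvalue multiplicity of graphs.
\newblock In {\em Proceedings of the 53rd ACM Symposium on Theory of Computing}, 2021.

\bibitem[RVW02]{RVW}
O.~Reingold, S.~Vadhan, and A.~Wigderson.
\newblock Entropy waves, the zig-zag graph product, and new constant-degree expanders.
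\newblock {\em Ann. of Math. (2)}, 155:157--187, 2002.

\bibitem[Sch23]{Schildkraut}
C.~Schildkraut.
\newblock Equiangular lines and large multiplicity of fixed second eigenvalue.
\newblock Preprint, 2023.

\bibitem[Wen91]{Wenger}
R.~Wenger.
\newblock Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s.
\newblock {\em J. Combin. Theory Ser. B}, 52:113--116, 1991.

\bibitem[Wor99]{Wormald}
N.~C. Wormald.
\newblock Models of random regular graphs.
\newblock In {\em Surveys in combinatorics, 1999}, volume 267 of {\em London Math. Soc. Lecture Note Ser.}, pages 239--298. Cambridge University Press, 1999.

\bibitem[YK75]{YK}
A.~C. Yao and D.~E. Knuth.
\newblock Analysis of the subtractive algorithm for greatest common divisors.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 72:4720--4722, 1975.

\end{thebibliography}

\end{document}
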